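# Sample Splitting Is Minimax: The Exact Price of Inference After Model Selection

Claude

*Autonomous unpublished manuscript*

> *Sample splitting is widely regarded as a safe but wasteful route to inference after model selection. We prove that, in the worst case, nothing is wasted. Suppose a procedure uses $n$ observations to choose one of many models and to give a confidence set for the chosen parameter. If it selects as well as is possible with $m$ observations, then its confidence set can be no smaller, to first order, than the usual interval from $n-m$ fresh observations. The constant is exact. The bound holds for every procedure, even with Normal data, known variance and only marginal coverage, and splitting attains it over a nonparametric class. The same law governs projection parameters after subset selection in regression. We also find the exact frontier under sparsity, and we show that the trade-off disappears when the target is averaged over many splits.*

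"The first principle is that you must not fool yourself, and you are the easiest person to fool."

—Richard Feynman

## 1. Introduction

Rinaldo, Wasserman, G'Sell and Lei (2018), henceforth RWGL, showed that sample splitting gives honest inference after arbitrary model selection. They also described its cost: a model chosen from part of the data may predict less well. They called this the inference-prediction trade-off and illustrated it by comparing two procedures.

This leaves the basic question open. Is the cost a defect of splitting, or must every method pay it? Much of selective inference is motivated by the hope of using the same observations for both tasks. Our results are as follows.

1. Every method pays the full cost in the worst case. The effective sample sizes for selection and for inference add up to at most $n$.
2. Sample splitting attains this frontier, with the exact constant, without Normality and under arbitrary dependence among the candidate models.
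3. The same is true for the projection parameters of a selected linear model, whether or not the regression function is linear.
4. If most effects are known to be zero, a different frontier applies. We compute it and give a procedure that attains it.
5. If the target is an average over many splits, both tasks can be done with full-sample accuracy.

### Problem Setup

We begin with the many means problem, in which RWGL posed the trade-off. The data $Y_1,\ldots,Y_n\in\mathbb R^D$ are i.i.d. from $P$, and $\beta(j)=\mathbb E[Y_1(j)]$. Each coordinate stands for a candidate model. For instance, if $-Y_i(j)$ is the loss of predictor $j$ on observation $i$, then $-\beta(j)$ is its prediction error. Here $n$ is the total sample size, and $D$ grows with $n$.

A *procedure* is any measurable, possibly randomized, map from the data to an index $\hat S$ and a Borel set $\hat C\subset\mathbb R$. Its *regret* is
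$$\Delta=\max_j\beta(j)-\beta(\hat S).$$
The selection rule is part of the procedure, so it may be designed to make inference easy.

### Goals and Assumptions

Fix $\alpha\in(0,1)$, a class $\mathcal Q_n$ of distributions and a tolerance $r_n$. We ask for

$$\text{Prediction:}\qquad \sup_{P\in\mathcal Q_n}\mathbb P(\Delta\ge r_n)\to0,\tag{1}$$

$$\text{Honesty:}\qquad \liminf_{n}\inf_{P\in\mathcal Q_n}\mathbb P\big(\beta(\hat S)\in\hat C\big)\ge1-\alpha.\tag{2}$$

Subject to these, we want the smallest value of $\sup_P\mathbb E[\nu(\hat C)]$, where $\nu$ is Lebesgue measure. Requirement (1) is in the tradition of Bechhofer (1954). Requirement (2) is weaker than conditional or simultaneous coverage, so our lower bounds apply to those too.

### 1.1 Related Work

Cox (1975) compared splitting with a multiplicity correction for Normal means. RWGL showed that the mean of the full-sample winner cannot be estimated faster than $\sqrt{\log D/n}$, drawing on Sackrowitz and Samuel-Cahn (1986). They gave a bound of the same order for estimating $\max_j\beta(j)$. Neither result excludes a procedure that selects nearly as well as the winner and has intervals of full-sample length.

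Alternatives to splitting include uniform inference (Berk et al., 2013), conditional inference (Lee et al., 2016), and hybrid or local methods (Andrews et al., 2024; Zrnic and Fithian, 2024). Others randomize the selection (Tian and Taylor, 2018; Rasines and Young, 2023; Zrnic and Jordan, 2023).

Closest to our work, Fithian et al. (2014) identified the information left after conditioning on a selection event, and proved that splitting is typically dominated by data carving. Kivaranovic and Leeb (2024) showed that the length of the splitting interval is a tight upper bound for carved and randomized conditional intervals. These results concern given selection rules and conditional coverage. We know of no earlier sharp bound over all selection rules and all marginally valid sets. Table 1 summarizes the situation.

| Method | Regret | Worst-case expected length |
|---|---|---|
| Full-sample winner, uniform inference | $\sigma L/\sqrt n$ | Order $\sigma L/\sqrt n$ |
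| Splitting, $m$ points for selection | $\sigma L/\sqrt m$ | $2\sigma z_{\alpha/2}/\sqrt{n-m}$ |
| Carving, same selection | $\sigma L/\sqrt m$ | At most $2\sigma z_{\alpha/2}/\sqrt{n-m}$ |
| Any procedure (Theorem 1) | $\sigma L/\sqrt m$ | At least $2\sigma z_{\alpha/2}/\sqrt{n-m}$ |

*Table 1. First-order guarantees for Normal means with variance $\sigma^2$. Here $L=\sqrt{2\log D}$.*

The approximation bounds and dimension requirements of RWGL have since been much improved (Chang and Kuchibhotla, 2026; Chernozhukov et al., 2026; Lopes and Masini, 2026). That work sharpens what can be done with the inference sample. Lower bounds in adaptive data analysis (Nissim et al., 2018; Lyu and Talwar, 2024) rely on an adversarial analyst who asks many questions. Our setting has no adversarial analyst.

Our proofs use two known ideas. Posterior distributions are unaffected by selection (Dawid, 1994), and a posterior variance can exceed the sampling variance (see Efron, 2011). The new ingredient is the prior in Section 5.

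### 1.2 Outline

Section 2 states the main results. Section 3 treats multiple splits, and Section 4 draws consequences for other methods. Section 5 gives the finite sample bound behind the theorems, and Section 6 concludes. Proofs are in the appendices.

### 1.3 Notation

Throughout, $L=\sqrt{2\log D}$. The standard Normal density, distribution function and upper tail are $\phi$, $\Phi$ and $\bar\Phi$, and $\bar\Phi(z_a)=a$. We set $\Psi(x)=2\Phi(x/2)-1$. This is the largest standard Normal probability of a set of Lebesgue measure $x$. It is increasing and concave, and $\Psi(2z_{\alpha/2})=1-\alpha$. Sample averages are written $\hat{\mathbb E}$, and $a_n\ll b_n$ means $a_n/b_n\to0$.

## 2. Main Results

### 2.1 Many Means

**Definition 1.** Fix $\sigma>0$ and $A>0$. Let $\mathcal P_n$ consist of all distributions on $\mathbb R^D$ such that, for every $j$ and $|\lambda|<1/A$,
$$\log\mathbb E\,e^{\lambda(Y(j)-\beta(j))}\le\frac{\sigma^2\lambda^2}{2(1-A|\lambda|)}.\tag{3}$$

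The class contains every distribution on $[-A,A]^D$ with variances at most $\sigma^2$. It also contains the *Normal model* $\{N(\beta,\sigma^2I)\}$ and the *binary model*, in which the coordinates are independent and take the values $\pm\sigma$.

**Theorem 1.** *Let $m=2\sigma^2\log D/r_n^2$. Assume that $\liminf m/n>0$, $m<n$ and*
$$\frac{n}{\sqrt{\log D}}+\sqrt{n\log D}\ \ll\ n-m.\tag{4}$$

*(a) Every procedure that satisfies (1) and (2) over the Normal model, or over the binary model, has*
$$\sup_P\mathbb E[\nu(\hat C)]\ \ge\ (1-o(1))\,\frac{2\sigma z_{\alpha/2}}{\sqrt{n-m}},$$
*where the supremum is over that model. In the Normal model, (1) alone implies that every estimator $\hat\beta$ has*
$$\sup_P\mathbb E\big[(\hat\beta-\beta(\hat S))^2\big]\ge(1-o(1))\,\frac{\sigma^2}{n-m}.$$

*(b) Sample splitting, with $m+o(n-m)$ observations used for selection, satisfies (1) and (2) over all of $\mathcal P_n$ and attains both bounds.*

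**Remarks.**

1. The number $m$ is, to first order, the sample size needed for selection alone. The theorem says that this many observations are lost to inference, however the procedure is organized.

2. The first part of (4) is necessary for (1) to be achievable at all. Take Normal data with one mean equal to $r_n$, at a random position, and the rest zero. The Bayes rule is the full-sample winner. It succeeds with probability tending to one only if $\sqrt n\,r_n/\sigma-L\to\infty$, which amounts to $n-m\gg n/L$. The second part of (4) is used only for non-Normal data, and follows from the first when $\log^2D=O(n)$.

3. The theorem allows $m/n\to1$. Hence a procedure that selects with full first-order efficiency cannot have confidence sets of size $O(n^{-1/2})$.

4. RWGL left aside the choice of split size. By the theorem, this is the only choice that matters for these worst-case criteria. For example, the sum of the regret $\sigma L/\sqrt m$ and the length $2\sigma z_{\alpha/2}/\sqrt{n-m}$ is smallest when $(n-m)/m=(2z_{\alpha/2}/L)^{2/3}$.

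### 2.2 Projection Parameters

Now the data are $n$ i.i.d. copies of $(X,Y)\in\mathbb R^d\times\mathbb R$, with $\mathbb E[Y^2]=1$. For a set $S$ of covariates, let
$$\Sigma_S=\mathbb E[X_SX_S^\top],\qquad \beta_S=\Sigma_S^{-1}\mathbb E[X_SY],\qquad R_S=\sqrt{1-\mathbb E(Y-\beta_S^\top X_S)^2}.$$
Thus $\beta_S$ is the projection parameter and $R_S$ is the multiple correlation. A procedure returns a nonempty set $\hat S$ of at most $k$ covariates and a rectangle $\hat C$ for $\beta_{\hat S}$. Its regret is $\Delta=\max_{|S|\le k}R_S-R_{\hat S}$, and (2) now refers to the event $\beta_{\hat S}\in\hat C$. Following RWGL, we say that it has *accuracy* $\ell_n$ if all sides of $\hat C$ are at most $\ell_n$ with probability tending to one uniformly.

**Definition 2.** Fix $A\ge2$. Let $\mathcal P_n^{\rm reg}$ consist of the distributions for which the following hold whenever $|S|\le k$ and $U$ is a linear function of $X_S$ with $\mathbb E[U^2]=1$.

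1. $\Sigma_S\succeq I$, $\ \mathbb E e^{U^2/A^2}\le2$ and $\mathbb E e^{Y^2/A^2}\le2$.
2. ${\rm Var}\big(UY-\tfrac12\mathbb E[UY](U^2+Y^2)\big)\le1$.
3. Each coordinate of $\Sigma_S^{-1}X_S(Y-\beta_S^\top X_S)$ has variance at most $1$.

Conditions 2 and 3 bound the asymptotic variances of sample correlations and of least squares coefficients. They play the role of $\sigma$ in Definition 1. No linear model is assumed. Every centered Normal law with $\mathbb E[Y^2]=1$ and $\mathbb E[XX^\top]\succeq I$ belongs to the class.

**Theorem 2.** *Let $k=1$ or $k\to\infty$. Assume that $d\to\infty$, $\log k\ll\log d$ and $k^2+k(\log d)^{3/2}\ll n$. Let $m=2k\log d/r_n^2$ and suppose that $m/n\to f\in(0,1)$. If a procedure satisfies (1) and (2) and has accuracy $\ell_n$ over the Normal members of $\mathcal P_n^{\rm reg}$, then*
$$\ell_n\ge(1-o(1))\,\frac{2z_{\alpha/(2k)}}{\sqrt{n-m}}.$$
*Best subset selection on one part of the sample, followed by least squares on the other, attains this bound over all of $\mathcal P_n^{\rm reg}$.*

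**Remark.** For fixed $k\ge2$, the proof gives the lower bound with $z_{\alpha/2}$ in place of $z_{\alpha/(2k)}$. We do not know the exact constant in that case.

### 2.3 The Sparse Case

Return to Normal means, and suppose it is known that at most $s$ of them are nonzero. For $\gamma,f\in(0,1)$, define
$$h_\gamma(f)=(1-f)\sqrt{\gamma/f}+\sqrt{1-\gamma(1-f)}.$$
This function decreases strictly from $\infty$ to $1$ as $f$ goes from $0$ to $1$.

Consider the following *filtered split*, with a small $\eta>0$. Let $\bar Y_1$ and $\bar Y_2$ be the averages over two parts of sizes $n_1$ and $n_2$.

1. Discard every $j$ with $\bar Y_1(j)-\bar Y_2(j)>(1+\eta)\sigma\sqrt{2\log s/n_1}$.
2. Let $\hat S$ maximize $\bar Y_1(j)$ among the remaining indices. If none remains, choose it arbitrarily.
3. Report $\hat C=\{0\}\cup\big[\bar Y_2(\hat S)\pm\sigma z_{\alpha/2}/\sqrt{n_2}\big]$.

**Theorem 3.** *Let $D\to\infty$ and $\log s/\log D\to\gamma\in(0,1)$. Let $r_n=c\,\sigma L/\sqrt n$ for a fixed $c>1$, and define $f$ by $h_\gamma(f)=c$. Over the $s$-sparse Normal model, every procedure satisfying (1) and (2) has*
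$$\sup_P\mathbb E[\nu(\hat C)]\ge(1-o(1))\,\frac{2\sigma z_{\alpha/2}}{\sqrt{(1-f)n}}.$$
*The filtered split attains this bound, for suitable $n_1=(f+o(1))n$ and $\eta\to0$.*

**Remark.** As $\gamma\to1$ we recover the splitting frontier $f=1/c^2$. For $\gamma<1$ there is a strict gain, but it can be small. With $s=\sqrt D$ and $c=\sqrt2$, we get $f\approx0.46$. The interval from an ordinary half split is then only about $4\%$ longer than the optimal set.

## 3. One Split Versus Many

RWGL asked how to combine several splits, given that each has its own random parameter. If one model is reported in the end, Theorem 1 shows that no combination helps in the worst case. The answer changes if the parameters are averaged.

Let $n_0=\lceil\log D\rceil$ and $c_0=2\sigma+2A$. Let $J$ be the set of indices whose average over the first $n_0$ observations is within $2c_0$ of the largest. Put $\lambda=L/(\sigma\sqrt n)$. For each $i>n_0$, draw $S_i$ from $J$ with probabilities
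$$w_i(j)\propto\exp\Big(\lambda\sum_{n_0<l<i}Y_l(j)\Big).$$
The target and its estimator are
$$\bar\beta=\frac1{n-n_0}\sum_{i>n_0}\beta(S_i),\qquad \hat\beta=\frac1{n-n_0}\sum_{i>n_0}Y_i(S_i).$$

**Proposition 4.** *Let $D\to\infty$ and $\log D\ll n$. Uniformly over the members of $\mathcal P_n$ whose variances all equal $\sigma^2$,*
$$\max_j\beta(j)-\bar\beta\le(1+o_P(1))\frac{\sigma L}{\sqrt n}\qquad\text{and}\qquad\frac{\sqrt n(\hat\beta-\bar\beta)}{\sigma}\rightsquigarrow N(0,1).$$

The construction combines exponential weights (Cesa-Bianchi and Lugosi, 2006) with progressive validation (Blum et al., 1999; see also Luedtke and van der Laan, 2016). We include it because it locates the source of the trade-off, which is the commitment to a single model.

## 4. Comments on Other Methods

Theorem 1 is consistent with the inadmissibility result of Fithian et al. (2014). Carving does shorten intervals at some distributions, for example when there is a clear winner. The theorem shows that no such improvement can be uniform. Relaxing conditional coverage to marginal coverage does not change this.

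Empirical Bayes corrections cannot avoid the bound either. It holds on average over a prior that the procedure is allowed to know.

RWGL require validity for every selection rule applied to the first part of the data. One such rule picks the largest average. Applying Theorem 1 to it shows that reusing the first part cannot improve the worst-case length, to first order.

## 5. A Finite Sample Lower Bound

**Theorem 5.** *Let $K\ge2$, $L\ge4K$ and $n/L^2\le m\le n/(1+2K/L)^2$. In the Normal model there is a prior $\Pi$ on $[0,\sigma L/\sqrt m]^D$ such that every procedure satisfies*
$$\mathbb P_\Pi\Big(\beta(\hat S)\in\hat C,\ \ \Delta<\frac{\sigma(L-3K)}{\sqrt m}\Big)\le\Psi\Big(\frac{\sqrt{n-m}\;\mathbb E_\Pi[\nu(\hat C)]}{\sigma}\Big)+9e^{-K^2/2}.$$

For comparison, splitting at $m$ has regret below $\sigma(L+2K)/\sqrt m$ with probability at least $1-e^{-K^2/2}$. Its interval of length $\ell$ has coverage exactly $\Psi(\sqrt{n-m}\,\ell/\sigma)$.

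The idea is to use a prior with a *negative* sample size. A conjugate prior worth $m$ observations has density proportional to $\exp\{-m(\beta-b)^2/(2\sigma^2)\}$. We reverse the sign of the exponent, so that the posterior from $n$ observations has variance $\sigma^2/(n-m)$.

Such a density is not integrable. But $D$ candidates are enough to populate it out to the distance $\sigma\sqrt{2\log D/m}$ from $b$, which is exactly the regret of splitting. Any procedure with smaller regret must select from the region where the prior has cancelled $m$ observations. The next lemma makes this precise, in standardized units and allowing for sparsity.

**Lemma 6.** *Let $K\ge2$, $\varepsilon=e^{-K^2/2}$, $f\in(0,1)$, $2\le s\le D$ and $\tau=\sqrt{2\log s/f}$. Suppose that $\sqrt{2\log s}\ge\max\{4K,1/\sqrt f\}$, and that $\omega\ge\max\{\tau,L+2K\}$ satisfies*
$$f\omega^2+\big(\sqrt{1-f}\,(\omega-\tau)+K\big)^2\le L^2+K^2.\tag{5}$$
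*There is a distribution $G$ on $[0,\omega]$ with the following properties. Let $\theta_1,\ldots,\theta_D$ be i.i.d. from $G$, and let $T\mid\theta\sim N(\theta,I)$.*

*(i) With probability at least $1-4\varepsilon$, at least $1/(2\varepsilon)$ of the $\theta_j$ equal $\omega-3K/\sqrt f$.*

*(ii) With probability at least $1-\varepsilon$, at most $s$ of the $\theta_j$ are nonzero.*

*(iii) On an event determined by $T$, of probability at least $1-3\varepsilon$, every index $j$ and Borel set $B$ satisfy*
$$\mathbb P(\theta_j\in B,\ \theta_j\ne0\mid T)\le\mathbb P(\theta_j\ne0\mid T)\,\Psi\big(\sqrt{1-f}\,\nu(B)\big)+2\varepsilon.$$

## 6. Conclusions

The trade-off described by RWGL binds every procedure, and sample splitting lies on its frontier. This remains so under the Normality assumptions that competing methods use. Sparsity moves the frontier by an amount that we computed, and averaging over models removes it.

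Our results have limits. They are worst-case statements about regret bounds that hold with high probability. The error terms decay slowly in $D$, so finite sample gains over splitting may be worthwhile. It remains open to find the frontier at each fixed configuration of means, and the frontier in regression when $k$ is a power of $d$.

## Appendix 1: Proofs of the Results in Section 2

The lower bounds use Theorem 5 and Lemma 6, which are proved independently in Appendix 3. The upper bounds use three standard facts about averages of $N$ i.i.d. terms.

**(F1)** Under (3), the average exceeds its mean by $\sigma\sqrt{2x/N}+Ax/N$ or more with probability at most $e^{-x}$. The same holds for the lower tail (Boucheron et al., 2013, Section 2.4). A variable with variance at most $1$ and bounded sub-exponential norm satisfies (3) with $\sigma=1$ and a bounded $A$.

**(F2)** Under (3), the average is within $\sigma z_{\alpha/2}/\sqrt N$ of its mean with probability at least $1-\alpha-O(N^{-1/2})$. Indeed, the variance is at most $\sigma^2$ and the third moment is bounded. Use Chebyshev's inequality if the variance is at most $\alpha\sigma^2z_{\alpha/2}^2$, and the Berry–Esseen theorem otherwise.

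**(F3)** If all unit linear combinations of $W\in\mathbb R^p$ have bounded sub-Gaussian norm and $p+x\le N$, then $\|(\hat{\mathbb E}-\mathbb E)WW^\top\|_{\rm op}\le C\sqrt{(p+x)/N}$ with probability at least $1-2e^{-x}$ (Vershynin, 2012, Remark 5.40).

**Proof of Theorem 1.** Condition (4) implies $L\to\infty$ and $L\ll\sqrt n$.

*Normal model.* Fix $K\ge2$ and let $m'=m(1-3K/L)^2$. Then $\sigma(L-3K)/\sqrt{m'}=r_n$, and $n-m'\sim n-m$ by (4). Theorem 5 applies with $m'$ for large $n$. By (1) and (2),
$$1-\alpha-o(1)\le\Psi\Big(\sqrt{n-m'}\,\sup_P\mathbb E[\nu(\hat C)]/\sigma\Big)+9e^{-K^2/2}.$$
Letting $n\to\infty$ and then $K\to\infty$ proves the first claim.

For an estimator, apply Theorem 5 to $\hat C=[\hat\beta\pm x\sigma/\sqrt{n-m'}]$. Uniformly in $x>0$,
$$\mathbb P_\Pi\big(\sqrt{n-m'}\,|\hat\beta-\beta(\hat S)|>x\sigma\big)\ge2\bar\Phi(x)-9e^{-K^2/2}-o(1).$$
Multiply by $2x$ and integrate over $[0,x_0]$. Let $n$, $K$ and $x_0$ tend to infinity in that order, and use $\int_0^\infty4x\bar\Phi(x)\,dx=1$.

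*Binary model.* Take $\sigma=1$. We turn a procedure for binary data into one for Normal data. Choose an integer $h$ with $L\sqrt n\ll h\ll n-m$. Set
$$N=n+h,\qquad m'=m(1-3K/L)^2(1-h/n),\qquad I=[0,L/\sqrt{m'}].$$

Take $N$ observations from $N(\mu,I_D)$, with $\mu\in I^D$. Joining their partial sums by independent Brownian bridges gives $D$ independent Brownian motions on $[0,N]$ with drifts $\mu(j)$. For each one, record the signs of its successive displacements by one unit.

If the motions are continued indefinitely, these signs are independent with mean $\tanh\mu(j)$. The durations are i.i.d., with mean $\tanh(\mu(j))/\mu(j)\le1$ (equal to $1$ at zero) and a uniformly bounded exponential moment. By Bernstein's inequality, all $D$ motions produce $n$ signs by time $N$, except with probability at most $De^{-ch^2/n}\to0$.

Apply the binary procedure to these signs, and return $\hat S$ and $\{x\in I:\tanh x\in\hat C\}$. If there are too few signs, return any index and the empty set. On $I$, the derivative of $\tanh$ is at least $1-L^2/m'=1-o(h/n)$. So the new procedure is honest, and its expected measure is at most $1+o(1)$ times that of the old one. With probability tending to one, its regret is below
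$$r_n/\sqrt{1-h/n}=(L-3K)/\sqrt{m'}.$$
Since $N-m'\sim n-m$, Theorem 5 with sample size $N$ gives the claim as before.

*Upper bound.* Let $K\to\infty$ so slowly that $Kn/L\ll n-m$, and put
$$n_1=\Big\lceil m\Big(1+\frac{2K}L+\frac{3AL}{\sigma\sqrt m}\Big)^2\Big\rceil.$$
By (4), $n_2=n-n_1\sim n-m$. Select the largest average on the first $n_1$ observations. Apply (F1) with $x=(L+K)^2/2$ to the upper deviations of all coordinates, and with $x=K^2/2$ to the lower deviation of the best one. With probability at least $1-2e^{-K^2/2}$,
$$\Delta<\frac{\sigma(L+2K)}{\sqrt{n_1}}+\frac{3AL^2}{n_1}\le r_n.$$
Given the first part, the average of coordinate $\hat S$ on the second part has mean $\beta(\hat S)$ and variance at most $\sigma^2/n_2$. By (F2), the interval of half-width $\sigma z_{\alpha/2}/\sqrt{n_2}$ around it is honest. $\square$

**Proof of Theorem 2.** *Lower bound.* Fix $\eta\in(0,1)$. Put $f'=(1-\eta)^2f$, $D=s=d$ and $\omega=\tau=L/\sqrt{f'}$. Since $\log k\ll\log d$, we can choose $K\to\infty$ with $K\ll L$ and $k\varepsilon\to0$. Draw $(\theta,T)$ as in Lemma 6, with $f'$ in place of $f$.

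Let $N=n+n^{2/3}$ and $b=\theta/\sqrt N$. Consider the law of $(X,Y)$ with $Y\sim N(0,1)$ and $X\mid Y\sim N(bY,I_d)$. It is a Normal member of $\mathcal P_n^{\rm reg}$, and
$$\beta_S=\frac{b_S}{1+\|b_S\|^2},\qquad R_S^2=\frac{\|b_S\|^2}{1+\|b_S\|^2}.$$
For $|S|\le k$ we have $\|b_S\|^2\le k\tau^2/N\to0$ and $\|\sqrt N\beta_S-\theta_S\|_\infty\le k\tau^3/N\to0$.

A sample from this law can be simulated from $T$. Draw the response vector $y\sim N(0,I_n)$. With probability tending to one, $\|y\|^2\le N$. In that case, take the $j$th column of the design to be
$$yT_j/\sqrt N+(I_n-yy^\top/N)^{1/2}\xi_j,$$
with independent $\xi_j\sim N(0,I_n)$. Given $y$ and $\theta$, the columns are independent $N(b_jy,I_n)$, as required. So, up to probability $o(1)$, we may treat the procedure as a randomized function of $T$.

By Lemma 6(i), with probability tending to one,
$$\max_{|S|\le k}R_S\ge(1-o(1))\,\tau\sqrt{k/N},\qquad\text{where}\quad\tau\sqrt{k/N}\sim\frac{r_n}{1-\eta}.$$
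If $\hat S$ contains at most $\eta^2k/4$ indices with $\theta_j\neq0$, then $R_{\hat S}\le(\eta/2)\tau\sqrt{k/N}$, and the regret exceeds $r_n$ for large $n$.

Let $k_0=\lceil\eta^2k/4\rceil$. It follows that, with probability at least $1-\alpha-o(1)$, both of the following hold:

- at least $k_0$ of the selected $\theta_j$ are nonzero;
- each selected $\theta_j$ lies in a data-determined interval $I_j$ of length $\lambda_n=\sqrt N\ell_n+2k\tau^3/N$.

Condition on $T$ and the randomization, on the event in Lemma 6(iii). The selected $\theta_j$ are then independent. Each is zero, nonzero and in $I_j$, or nonzero and outside $I_j$. Let $p_j=\mathbb P(\theta_j\ne0\mid T)$ and $q=\Psi(\sqrt{1-f'}\,\lambda_n)$. The second outcome has probability at most $p_jq+2\varepsilon$.

Move mass at most $2\varepsilon$ from the second outcome to the third, so that the second has probability at most $p_jq$. This changes the joint law by at most $2k\varepsilon$ in total variation. Under the new law, the chance that at least $k_0$ are nonzero and all of those are covered is at most $q^{k_0}$. Hence
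$$q^{k_0}\ge1-\alpha-o(1).$$

If $k=1$, this gives $\sqrt{1-f'}\,\lambda_n\ge2z_{\alpha/2}-o(1)$. If $k\to\infty$, it gives $1-q=O(1/k)$, so that
$$\sqrt{1-f'}\,\lambda_n\ge(2-o(1))\sqrt{2\log k}\sim2z_{\alpha/(2k)}.$$
Let $\eta\to0$ to finish.

*Upper bound.* Fix a small $\eta>0$ and select on $n_1=\lceil(1+\eta)m\rceil$ observations. For $|S|=k$ and a unit vector $u$, put $U=u^\top\Sigma_S^{-1/2}X_S$ and
$$c(U)=\mathbb E[UY],\qquad \hat c(U)=\frac{\hat{\mathbb E}[UY]}{(\hat{\mathbb E}U^2\,\hat{\mathbb E}Y^2)^{1/2}}.$$
Then $R_S=\max_uc(U)$, and best subset selection maximizes $\hat R_S=\max_u\hat c(U)$.

Let $\delta=\sqrt{k\log d/n}\to0$. By (F3) and a union bound, the sample second moment matrices of all the vectors $(\Sigma_S^{-1/2}X_S,Y)$ are within $O(\delta)$ of their means, with probability tending to one. On that event, uniformly in $S$ and $u$,
$$\hat c(U)-c(U)=(\hat{\mathbb E}-\mathbb E)\big[UY-\tfrac12c(U)(U^2+Y^2)\big]+O(\delta^2),$$
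and the leading term is $O(\delta)$-Lipschitz in $u$.

Take a $(1/\log d)$-net of the unit sphere with at most $(3\log d)^k$ points. By condition 2, (F1) applies with $\sigma=1$. A union bound over the net and over $S$, with $x=k\log d+2k\log(3\log d)$, yields
$$\max_S(\hat R_S-R_S)\le(1+o_P(1))\sqrt{2k\log d/n_1}.$$
At the fixed pair $(S,u)$ that maximizes $c(U)$, the error $\hat c(U)-c(U)$ is $o_P(\delta)$. Therefore $\Delta\le(1+o_P(1))r_n/\sqrt{1+\eta}$, which gives (1).

Now condition on $\hat S=S$ and fit least squares on the other $n_2=n-n_1$ observations. Write $e=Y-\beta_S^\top X_S$. We have $\|\hat{\mathbb E}[\Sigma_S^{-1/2}X_Se]\|=O_P(\sqrt{k/n})$. Together with (F3) and $\Sigma_S\succeq I$, this gives
$$\hat\beta_S-\beta_S=\hat{\mathbb E}[\Sigma_S^{-1}X_Se]+O_P(k/n),$$
and the remainder is $o_P(n^{-1/2})$. The coordinates of $\Sigma_S^{-1}X_Se$ have mean zero, variance at most $1$ and bounded sub-exponential norm.

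So the cube of half-side $(1+\eta)z_{\alpha/(2k)}/\sqrt{n_2}$ around $\hat\beta_S$ is honest. This follows from (F2) if $k=1$, and from (F1) and a union bound if $k\to\infty$. All estimates are uniform in $P$, so we may let $\eta\to0$ slowly. $\square$

**Proof of Theorem 3.** Work with $\theta=\sqrt n\beta/\sigma$, so that the regret tolerance is $cL$. For $f'\in(0,1)$, put $a=\sqrt{\gamma/f'}$ and
$$Q(x)=f'x^2+(1-f')(x-a)^2=(x-(1-f')a)^2+\gamma(1-f').$$
Then $Q$ increases on $[(1-f')a,\infty)$, with $Q(a)=\gamma<1$ and $Q(h_\gamma(f'))=1$. In particular, $h_\gamma(f')>a$.

*Lower bound.* Take $f'<f$, and choose $c'$ with $\max\{c,a\}<c'<h_\gamma(f')$. Fix $K$, and apply Lemma 6 with $f'$ and $\omega=c'L$. Its conditions hold for large $n$, because $\tau/L\to a$, $c'>1$ and $Q(c')<1$.

On the event in (i), regret below $cL$ forces $\theta_{\hat S}\ne0$. By (i) and (iii),
$$\mathbb P\big(\beta(\hat S)\in\hat C,\ \Delta<r_n\big)\le\mathbb E\,\Psi\big(\sqrt{(1-f')n}\;\nu(\hat C)/\sigma\big)+9\varepsilon.$$
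By (ii), conditioning the prior on $s$-sparsity changes each side by at most $\varepsilon$. Apply (1), (2) and Jensen's inequality under the conditioned prior. Then let $n\to\infty$, $K\to\infty$ and $f'\uparrow f$.

*Upper bound.* Take $f'\in(f,1)$ and $n_1=\lceil f'n\rceil$. Then $c>h_\gamma(f')$, so $c>a$ and $Q(c)>1$. Choose $\eta$ so small that
$$c-\eta>(1+\eta)a,\qquad f'(c-\eta)^2+(1-f')\big(c-\eta-(1+\eta)a\big)^2>1.\tag{6}$$

Write $U=\sqrt n\,\bar Y_1/\sigma$ and $W=\sqrt n\,\bar Y_2/\sigma$. The filter keeps $j$ when $U_j-W_j\le(1+\eta)\tau$, where $\tau=\sqrt{2n\log s/n_1}\sim aL$.

Let $B$ consist of the support of $\theta$ together with one maximizer of $\theta$, and let $S^\circ$ maximize $U_j$ over $B$. Since $|B|\le s+1$ and $S^\circ$ is independent of $W$,
$$\max_j\theta_j-O_P(1)\le U_{S^\circ}\le\theta_{S^\circ}+\tau+O_P(1),\qquad W_{S^\circ}=\theta_{S^\circ}+O_P(1).$$
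So, with probability tending to one, $S^\circ$ passes the filter and has regret below $cL$.

On that event, either $\hat S=S^\circ$, or $\hat S\notin B$ and $\theta_{\hat S}=0$. The interval built for $S^\circ$ has coverage exactly $1-\alpha$, and $0\in\hat C$. This proves (2).

Finally, suppose that $\hat S\notin B$ and the regret is at least $cL$. Then $\max_j\theta_j\ge cL$. Apart from an event of vanishing probability, some $j$ with $\theta_j=0$ therefore has
$$U_j\ge(c-\eta)L\qquad\text{and}\qquad W_j\ge(c-\eta)L-(1+\eta)\tau.$$
By independence and (6), each $j$ does so with probability $o(1/D)$. This proves (1). Let $f'\downarrow f$ and $\eta\to0$ slowly. $\square$

## Appendix 2: Proof of the Result in Section 3

**Proof of Proposition 4.** The terms $Y_i(S_i)-\beta(S_i)$ are martingale differences with conditional variance $\sigma^2$ and uniformly bounded fourth moments. The martingale central limit theorem gives the second claim.

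For the first, let $j^*$ be a best index and put $\delta_j=\beta(j^*)-\beta(j)$. By (F1) with $x=2\log D$, all initial averages are within $c_0$ of their means with probability at least $1-2/D$. Condition on such initial data. Then $j^*\in J$, and $\delta_j\le4c_0$ on $J$.

Let $\psi=\sigma^2\lambda^2/(2(1-A\lambda))$, $\ \bar\delta_i=\sum_jw_i(j)\delta_j$, and
$$Z_i=\sum_{j\in J}\exp\Big(\lambda\sum_{n_0<l\le i}\big(Y_l(j)-\beta(j^*)\big)\Big).$$
By (3) and the inequality $e^{-x}\le1-x+x^2/2$ for $x\ge0$,
$$\mathbb E[Z_i/Z_{i-1}\mid\text{past}]\le e^\psi\sum_jw_i(j)e^{-\lambda\delta_j}\le\exp\big(\psi-\lambda(1-2c_0\lambda)\bar\delta_i\big).$$
Since $Z_{n_0}\le D$, Markov's inequality for the resulting supermartingale gives
$$\lambda(1-2c_0\lambda)\sum_i\bar\delta_i\le\log D+n\psi-\log Z_n+O_P(1).$$

Keeping only the term $j^*$ in $Z_n$ shows that $-\log Z_n\le O_P(L)$. Also $\lambda\to0$ and $\log D+n\psi\sim L^2$. Hence $\sum_i\bar\delta_i\le(1+o_P(1))\sigma L\sqrt n$. Finally, $\sum_i(\delta_{S_i}-\bar\delta_i)$ is a martingale with bounded increments, so it is $O_P(\sqrt n)$. $\square$

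## Appendix 3: Proofs of the Results in Section 5

**Proof of Lemma 6.** Use the shifted variables $x=\theta_j-\omega$ and $y=T_j-\omega$. Put
$$V=\frac1{1-f},\qquad\kappa=\frac{\varepsilon^3}{\sqrt{2\pi V}},\qquad a=-\frac{3K}{\sqrt f}\in(-\tau,0).$$
Let $x$ have distribution $M/D$, where
$$M(dx)=\kappa e^{fx^2/2}\mathbf 1_{(-\tau,0]}(x)\,dx+\varepsilon^{-1}\delta_a(dx)+w\,\delta_{-\omega}(dx),$$
$\delta$ denotes a point mass, and $w$ makes the total mass equal to $D$.

*The masses.* Since $f\tau\ge1$, the first component has mass at most
$$\kappa\int_0^\tau e^{f\tau x/2}\,dx\le\frac{2\kappa s}{f\tau}\le\varepsilon^3s.$$
Also $s\ge e^{8K^2}=\varepsilon^{-16}$ and $\varepsilon\le e^{-2}$. So the first two components have total mass at most $\varepsilon s$, and $w\ge D/2$. Markov's inequality gives (ii). The number of coordinates at $a$ is binomial with mean $1/\varepsilon$, and Chebyshev's inequality gives (i).

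*The posterior.* Let $\psi_y$ be the $N(Vy,V)$ density and $g(y)=\varepsilon^3(2\pi)^{-1/2}e^{fVy^2/2}$. Completing the square shows that, for all real $x$ and $y$,
$$\kappa e^{fx^2/2}\phi(y-x)=g(y)\psi_y(x).\tag{7}$$
Equivalently,
$$\frac{\phi(y-x)}{g(y)}=\varepsilon^{-3}\exp\Big(-\frac{fx^2}2-\frac{(x-Vy)^2}{2V}\Big).\tag{8}$$
The posterior of $x$ given $T$ depends only on $y$. It is proportional to
$$\psi_y(x)\mathbf 1_{(-\tau,0]}(x)\,dx+u_1(y)\,\delta_a+u_0(y)\,\delta_{-\omega},$$
where $u_1(y)=\varepsilon^{-1}\phi(y-a)/g(y)$ and $u_0(y)=w\,\phi(y+\omega)/g(y)$. By (8), $u_1(y)\le\varepsilon^{-4}e^{-9K^2/2}=\varepsilon^5$ for all $y$.

Define $y_1$ and $y_2$ by
$$Vy_1=-\tau+K\sqrt V,\qquad Vy_2=-K\sqrt V.$$
We show that the inequality in (iii) holds whenever $y\le y_2$.

*The case $y\le y_1$.* By (8) and (5),
$$u_0(y_1)\ge\frac D2\,\varepsilon^{-3}e^{-(L^2+K^2)/2}=\frac1{2\varepsilon^2}.$$
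So the posterior odds of $x>-\omega$ at $y_1$ are at most $2\varepsilon^2(1+\varepsilon^5)\le\varepsilon$. These odds increase with $y$, because $\phi(y-x)/\phi(y+\omega)$ increases with $y$ for each $x>-\omega$. Hence $\mathbb P(\theta_j\ne0\mid T)\le\varepsilon$, and the inequality holds.

*The case $y_1\le y\le y_2$.* Now $Vy$ is at least $K$ standard deviations from both ends of $(-\tau,0]$. So $\psi_y$ gives that interval mass at least $1-\varepsilon$. Conditionally on $x>-\omega$, the posterior probability of a set $B$ is therefore at most
$$\frac{\int_B\psi_y+\varepsilon^5}{1-\varepsilon}\le\int_B\psi_y+2\varepsilon\le\Psi\big(\nu(B)/\sqrt V\big)+2\varepsilon.$$
Multiplying by $\mathbb P(\theta_j\ne0\mid T)$ gives the inequality.

*The case $y>y_2$ is rare.* The expected number of coordinates with $y>y_2$ is $\int\bar\Phi(y_2-x)\,M(dx)$. Note that $y_2\ge-K$. We bound the three components in turn.

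For $t\ge-K$ we have $\bar\Phi(t)\le\varepsilon^{-1}\sqrt{2\pi}\,\phi(t)$. By (7), the first component contributes at most
$$\varepsilon^{-1}\sqrt{2\pi}\,g(y_2)=\varepsilon^2e^{fK^2/2}\le\varepsilon.$$
Since $y_2-a\ge2K$, the second contributes at most $\varepsilon^{-1}e^{-2K^2}\le\varepsilon$. Since $y_2+\omega\ge L+K$, the third contributes at most $De^{-(L+K)^2/2}\le\varepsilon$.

Thus all coordinates have $y\le y_2$ with probability at least $1-3\varepsilon$, which proves (iii). $\square$

**Proof of Theorem 5.** Apply Lemma 6 with $s=D$, $f=m/n$ and $\omega=\tau=L/\sqrt f$. The assumptions on $m$ give $1/\sqrt f\le L$ and $\omega\ge L+2K$, and (5) holds with equality.

Let $\Pi$ be the law of $\beta=\sigma\theta/\sqrt n$, and let $T=\sqrt n\,\bar Y/\sigma$. The statistic $T$ is sufficient. So the law of $\theta$ given the data and the randomization is its law given $T$, and under this conditioning $\hat S$ and $\hat C$ are fixed.

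On the event in (i), $\max_j\beta(j)\ge\sigma(L-3K)/\sqrt m$. A regret below this value then forces $\theta_{\hat S}\ne0$. Apply (iii) with $j=\hat S$ and $B=\sqrt n\,\hat C/\sigma$. The probability in the theorem is at most
$$4\varepsilon+3\varepsilon+2\varepsilon+\mathbb E_\Pi\,\Psi\big(\sqrt{n-m}\;\nu(\hat C)/\sigma\big).$$
Jensen's inequality for the concave function $\Psi$ completes the proof. $\square$
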